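\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{slogan}[thm]{Slogan}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{notn}[thm]{Notation}
\newtheorem{constr}[thm]{Construction}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\Einf}{\mathbb{E}_\infty}
\newcommand{\C}{\mathcal{C}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Gm}{\widehat{\mathbb{G}}_m}
\newcommand{\Ga}{\widehat{\mathbb{G}}_a}
\newcommand{\Mell}{\mathcal{M}_{\mathrm{ell}}}
\newcommand{\Mbar}{\overline{\mathcal{M}}_{\mathrm{ell}}}
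\newcommand{\Ms}{\mathcal{M}^{s}_{\mathrm{ell}}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Lat}{\mathrm{Lat}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Or}{\mathrm{Or}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Nat}{\operatorname{Nat}}

\begin{document}

\title{The Goerss--Hopkins--Miller--Lurie theorem for motivic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a sheaf of motivic $\Einf$ ring spectra on the compactified moduli stack of elliptic curves, whose affine sections are the motivic elliptic cohomology theories. It is defined over $\Spec \Z$, with no localization or completion, and it exists already in non-$\mathbb{A}^1$-invariant motivic spectra. We also prove a motivic form of Lurie's theorem on $p$-divisible groups, at every height. Both results come from a flatness theorem for spectral formal groups.
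\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Summary}

The Goerss--Hopkins--Miller theorem assembles the elliptic cohomology theories into a sheaf of $\Einf$ rings on the moduli stack $\Mbar$ \cite{TMF}. This coherence is what makes it possible to take global sections, and so to define topological modular forms. Lurie's theorem does the same for versal families of one-dimensional $p$-divisible groups \cite{BL,EllII}.

All of these cohomology theories have motivic counterparts, by the Landweber exact functor theorem of Naumann--Spitzweck--{\O}stv{\ae}r \cite{NSO} and its non-$\mathbb{A}^1$-invariant extension by Annala--Hoyois--Iwasa \cite{AHI2}. However, those theorems work in homotopy categories, so they produce neither $\Einf$ structures nor diagrams of which one could take a limit. Mazel-Gee extended Goerss--Hopkins obstruction theory to $\infty$-categories with this problem in view \cite{MG}. He applied it to the motivic Morava $E$-theories \cite{MG2}, as a first step towards a moduli-theoretic construction of motivic modular forms. Earlier, Gepner--Snaith had raised the prospect of an algebraic version of Lurie's approach to elliptic cohomology \cite{GS}.

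In this paper we give such a construction.

\begin{slogan}
The $\Einf$ rings of Goerss--Hopkins--Miller and Lurie, and the diagrams that they form, are defined over $\Spec \Z$.
\end{slogan}

\noindent The precise statements are Theorems \ref{thm.ell} and \ref{thm.lurie}. They hold over every base scheme and at every prime, including the residue characteristics.

\begin{rem}
Gheorghe--Isaksen--Krause--Ricka construct a $2$-complete connective ring of motivic modular forms over $\mathbb{C}$, using a topological model for the cellular category \cite{GIKR}; see also \cite{Ricka} for work over $\mathbb{R}$. These works aim at a prescribed mod $2$ cohomology. Our subject is the sheaf of elliptic theories and its global sections. We make no claim about connective covers, and we do not construct multiplicative norms.
\end{rem}

\subsection{Obstructions and orientations}

We use no obstruction theory. We follow Lurie's idea of defining the desired ring by a universal property, as the ring that classifies orientations of a spectral formal group \cite{EllII}. To make this motivic, we replace $\mathbb{CP}^\infty$ by the Picard stack. For the multiplicative group, the result is the Snaith presentation of algebraic K-theory \cite{GS,SO,AI}.

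The difficulty is to compute the resulting ring, since the homotopy groups of algebraic cobordism over $\Z$ are unknown. We avoid them by proving that the spectral moduli stack of elliptic curves is \emph{flat} over the spectral moduli stack of formal groups. Flatness survives base change to any ring at all, and the computation follows.

The proof of flatness uses the same tools as Lurie's proof of even periodicity \cite[\S 6]{EllII}, namely the stratification by height and the connected--\'etale sequence. The link between spectral stacks of formal groups and cellular motivic spectra over $\mathbb{C}$ was studied by Gregoric \cite{Greg}. Gluing in the cusp along the Tate curve is a familiar device in topology; see \cite{HL,DL}.

\subsection{Conventions}

We work in $\infty$-categories, following \cite{HA,SAG}. A \emph{ring} is an $\Einf$ ring unless we call it discrete. Cotangent complexes are those of $\Einf$ rings. A ring is \emph{Artinian} if it is connective, $\pi_0$ is an Artinian local ring, and $\bigoplus_i \pi_i$ has finite length.

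Formal groups are one-dimensional. We write $L$ for the Lazard ring and, at a given prime, $I_h = (p,v_1,\ldots,v_{h-1})$. We write $\Lat$ for the category of finitely generated free abelian groups. Schemes are quasicompact and quasiseparated.

\subsection{Outline}

\begin{itemize}
\item In \S\ref{s.overview}, we state the main theorems and describe their proofs.
\item In \S\ref{s.algebra}, we define flat families of spectral formal groups.
\item In \S\ref{s.halgebra}, we prove that versal families are flat.
\item In \S\ref{s.geometry}, we construct motivic orientation classifiers.
\item In \S\ref{s.hgeometry}, we compute the orientation classifier of a flat family.
\item In \S\ref{s.realization}, we deduce the main theorems.
\end{itemize}

\section{Informal overview}\label{s.overview}

\subsection{Motivic categories}

Let $\MS_S$ be the $\infty$-category of motivic spectra over a scheme $S$, without $\mathbb{A}^1$-invariance \cite{AHI1}.

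\begin{defn}
A \textbf{motivic category} is a compactly generated, presentably symmetric monoidal stable $\infty$-category $\C$, equipped with a symmetric monoidal left adjoint $\MS_\Z \to \C$.
\end{defn}

\noindent Examples are $\MS_S$ and the Morel--Voevodsky category $\SH(S)$, for any $S$. Taking complex points makes spectra and genuine $C_2$-spectra into motivic categories as well.

For $A,X,Y \in \C$ we write $A_{**}(Y;X) = [\Sigma^{**}Y, A \otimes X]$. Let $G$ be a formal group over a discrete ring, with cotangent line $\omega$. Put $\omega^\star = \bigoplus_{k \in \Z} \omega^{\otimes k}$, with $\omega$ in bidegree $(2,1)$. A coordinate on $G$ gives a graded formal group law, and so a map $L \to \omega^\star$.

\begin{defn}
Suppose that $E \in \CAlg(\C)$ has an orientation and a ring map $\omega^\star \to E_{2*,*}$ carrying this formal group law to that of the orientation. We say that $E$ \textbf{realizes} $G$ if the \textbf{Conner--Floyd map}
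\[ \varphi : \MGL_{**}(Y;X) \otimes_L \omega^\star \longrightarrow E_{**}(Y;X) \]
is an isomorphism for all compact $Y$ and all $X$.
\end{defn}

\noindent In particular, such an $E$ represents the motivic Landweber theory of $G$.

\subsection{The realization theorems}

For $A \in \CAlg(\C)$, write $\Gamma(A)$ for the ring spectrum of maps from the unit to $A$. We define orientations of formal groups over $\Gamma(A)$ in \S\ref{s.geometry}. Roughly, they are isomorphisms with the formal group given by the $A$-cohomology of the Picard stack.

\begin{thm}\label{thm.ell}
There is a sheaf $\oO^\mot$ on the \'etale site of $\Mbar$, valued in $\CAlg(\MS_\Z)$, with the following properties. Let $\C$ be a motivic category. For $U$ affine and \'etale over $\Mbar$, write $\oO^\mot_\C(U)$ for the image of $\oO^\mot(U)$ in $\C$.
\begin{enumerate}
\item The ring $\oO^\mot_\C(U)$ realizes the formal group of the generalized elliptic curve over $U$, and $\oO^\mot_\C$ is again a sheaf.
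\item If $U$ lies over $\Mell$, then maps $\oO^\mot_\C(U) \to A$ classify oriented strict elliptic curves over $\Gamma(A)$, together with a lift to $U$ of the underlying classical curve.
\item For $\C = \Sp$, the restriction of $\oO^\mot_\C$ to $\Mell$ is Lurie's sheaf $\oO^{\mathrm{top}}$.
\end{enumerate}
\end{thm}

\noindent Thus every motivic category contains $\Einf$ rings of modular forms
\[ \mathrm{Tmf}_\C = \Gamma(\Mbar, \oO^\mot_\C), \qquad \mathrm{TMF}_\C = \Gamma(\Mell, \oO^\mot_\C) , \]
and versions with level structure for all \'etale covers. Taking $\C = \MS_S$ for varying $S$ gives elliptic cohomology theories on all schemes, valued in $\Einf$ rings. (We assert compatibility with base change only for sections over affines.)

Next, let $R_0$ be an $F$-finite noetherian $\F_p$-algebra, and let $\bG_0$ be a nonstationary one-dimensional $p$-divisible group over $R_0$. It has a spectral deformation ring $R^{\mathrm{un}}$ \cite[Theorem 3.4.1]{EllII}. We call $\bG_0$ \textbf{versal} if $\pi_0 R^{\mathrm{un}}/p = R_0$; this is the usual Kodaira--Spencer condition. Examples are the universal deformation of a height $n$ formal group over $k[[u_1,\ldots,u_{n-1}]]$, for $k$ perfect, and the affine \'etale charts of the special fibers of the Shimura varieties of \cite{BL}.

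\begin{thm}\label{thm.lurie}
There is a functor from versal pairs $(R_0,\bG_0)$ to $\CAlg(\MS_\Z)$ whose value realizes, in every motivic category, the formal group of the universal deformation of $\bG_0$. Its complex Betti realization is the even periodic ring constructed by Lurie.
\end{thm}

\subsection{The method}

A formal group $G$ over a connective ring $R$ has an orientation classifier $E_G \in \CAlg(\MS_\Z)$ for formal reasons. Let $M$ be periodic algebraic cobordism. Then $\Gamma(M)$ carries a formal group $H$, and we will see that
\[ E_G \otimes M \simeq B(G,H) \otimes_{\tau_{\geq 0}\Gamma(M)} M , \]
where $B(G,H)$ is the ring classifying isomorphisms between $G$ and $H$.

Call $(R,G)$ \emph{flat} if $B(G,H)$ is flat over the base of $H$ for \emph{every} formal group $H$. Flatness is exactly what is needed for $E_G$ to realize $\pi_0 G$ (Theorem \ref{thm.CF}). It can be tested over discrete rings, and ultimately over fields. There it says that the spectral deformations of a $p$-divisible group with fixed identity component form a classical formal scheme, and this follows from Serre--Tate coordinates (Theorem \ref{thm.flat}).

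\section{Algebra}\label{s.algebra}

\subsection{Foundations of formal groups}

We use the following description of spectral formal groups from \cite[\S 1]{EllII}. A formal group $G$ over a ring $R$ is determined by the functor
\[ \oO_G : \Lat \to \CAlg_R \]
that takes $\Lambda$ to the ring of functions on $\Hom(\Lambda,G)$. Zariski-locally on $R$ we have $\pi_* \oO_G(\Z^r) = \pi_*R[[x_1,\ldots,x_r]]$, and $\oO_G$ takes direct sums to completed tensor products. Every functor with these properties comes from a formal group. Homomorphisms correspond to continuous natural transformations.

The ring $\oO_G(\Lambda)$ is dual to a coalgebra $C_G(\Lambda)$ that is projective over $R$. The base change of $G$ to an $R$-algebra $A$ has functions $\Hom_R(C_G(\Lambda),A)$, which is the completion of $\oO_G(\Lambda) \otimes_R A$. Formal groups over $R$ are the same as formal groups over $\tau_{\geq 0}R$, and over a discrete ring they are the classical ones.

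\begin{notn}
A \textbf{family} is a pair $(R,G)$ of a connective ring and a formal group over it. We write $\pi_0 G$ for the underlying classical formal group, $I$ for the augmentation ideal of $\oO_G(\Z)$, and $\omega$ for the dualizing line, a projective $R$-module of rank one. A \textbf{coordinate} is a section $x : \omega \to I$ of the projection $I \to \omega$. Up to homotopy, this is the same as a coordinate on $\pi_0 G$. We write $\omega^\star$ for the graded ring associated to $\pi_0 G$.
\end{notn}

\subsection{Flat families}

\begin{lem}\label{lem.isom}
Let $(R,G)$ and $(P,H)$ be families. The functor that takes an $R \otimes P$-algebra $A$ to the space of isomorphisms $H_A \simeq G_A$ is corepresented by a connective algebra $B(G,H)$.
\end{lem}

\begin{proof}
The space of homomorphisms $H_A \to G_A$ is
\[ \Nat_{\Lambda \in \Lat} \big( \oO_G(\Lambda), \Hom_P(C_H(\Lambda),A) \big) , \]
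computed in $\CAlg_R$. Indeed, naturality for $\Lambda \to 0$ makes such a transformation preserve augmentation ideals. So it is continuous, and it extends uniquely over the completed base change of its source.

This functor of $A$ is accessible and preserves limits. It is unchanged on replacing $A$ by $\tau_{\geq 0}A$, because $\oO_G(\Lambda)$ is connective and $C_H(\Lambda)$ is projective. Hence it is corepresented by a connective algebra. Now pass to the affine open locus on which the induced map of dualizing lines is invertible.
\end{proof}

The formation of $B(G,H)$ commutes with base change in each variable, and $\pi_0 B(G,H)$ classifies isomorphisms of the classical formal groups.

\begin{defn}
A family $(R,G)$ is \textbf{flat} if $B(G,H)$ is a flat $P$-module for every family $(P,H)$.
\end{defn}

\begin{obs}\label{obs.flat}
A connective $P$-module is flat if and only if its base change to $\pi_0 P$ is flat. A classical formal group is Zariski-locally pulled back from $L$. So it suffices to test flatness against the universal formal group law over $L$.

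If $R \to R'$ is flat, then so is $B(G,H) \to B(G_{R'},H)$. Hence flat families are stable under flat base change, and flatness descends along faithfully flat maps.
\end{obs}

\section{Homotopical algebra}\label{s.halgebra}

\subsection{Versal families}

We use three facts from \cite[\S 2]{EllII} about $p$-divisible groups over an Artinian ring of residue characteristic $p$.
\begin{itemize}
\item Every $p$-divisible group is canonically an extension of an \'etale one by a connected one. Conversely, any such extension, formed in sheaves for the finite flat topology, is $p$-divisible.
\item \'Etale $p$-divisible groups deform uniquely.
\item Passage to the identity component embeds connected $p$-divisible groups fully faithfully into formal groups, and does not change their Artinian points.
\end{itemize}

\begin{defn}\label{def.versal}
A family $(R,G)$ is \textbf{versal} if the following conditions hold.
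\begin{enumerate}
\item[(a)] The ring $\pi_0 R$ is noetherian and $\pi_0 G$ is Landweber exact. For each prime $p$ and each $h \geq 1$, the stratum $\{ I_h = 0,\ v_h \neq 0 \}$ of $\Spec \pi_0 R$ is regular.
\item[(b)] The ring $R \otimes \Q$ is discrete.
\item[(c)] For each prime $p$ that is not invertible in $\pi_0 R$, there is a $p$-divisible group $\bG$ over $R$ whose identity component is $G$ wherever $p$ is nilpotent, and which has the following property. Let $x : R \to \kappa$ be a map to an algebraically closed field of characteristic $p$, and let $A$ be Artinian with residue field $\kappa$. Then $\bG$ induces an equivalence from the space of lifts of $x$ to $A$ to the space of deformations of $\bG_x$ to $A$.
\end{enumerate}
\end{defn}

\begin{ex}\label{ex.versal}
The following families are versal.
\begin{enumerate}
\item The family $(\bbS,\Gm)$. Here (c) holds with $\bG = \mu_{p^\infty}$, whose Cartier dual is \'etale.
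\item The ring $R^{\mathrm{un}}$ of a versal pair $(R_0,\bG_0)$, with the formal group of the universal deformation. Here (c) is the universal property of $R^{\mathrm{un}}$.
\item Any affine \'etale chart of $\Ms$, with the formal completion of the universal curve.
\end{enumerate}
In (3), $\Ms$ is the spectral Deligne--Mumford stack of strict elliptic curves, whose truncation is $\Mell$ \cite[Theorem 2.4.1]{EllI}. Condition (c) is Lurie's Serre--Tate theorem \cite[\S 7]{EllI}, \cite[\S 7]{EllII}. This says that lifting a strict elliptic curve along a square-zero extension of connective rings in which $p$ is nilpotent is the same as lifting its $p$-divisible group. Over such rings, the identity component of the $p$-divisible group is the formal completion of the curve.

In (2) and (3), condition (a) is classical: at a point of height $h$, the elements $p,v_1,\ldots,v_{h-1}$ belong to a regular system of parameters. Condition (b) follows from Lurie's theorem that the topological orientation classifier has no odd homotopy and has the same $\pi_0$ as $R$ \cite[Theorems 6.0.3 and 7.0.1]{EllII}. Indeed, the rationalization of that classifier is $\bigoplus_{k \in \Z} \Sigma^{2k}\omega^{\otimes k} \otimes \Q$.
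\end{ex}

\subsection{Fibers in characteristic zero}

\begin{lem}\label{lem.rational}
For the additive group over $\Q$, we have $B(\Ga,\Ga) \simeq \Q[u^{\pm 1}]$.
\end{lem}

\begin{proof}
The ring $\oO_{\Ga}(\Lambda)$ is the completion of the free $\Q$-algebra on $\Lambda_\Q = \Lambda \otimes \Q$. So the space of endomorphisms of $\Ga$ over a $\Q$-algebra $A$ is
\[ \prod_{n \geq 0} \Nat\big(\Lambda_\Q, \mathrm{Sym}^n(\Lambda_\Q) \otimes A\big) , \]
computed in $\Q$-module spectra. Multiplication by $2$ is a natural endomorphism of the identity of $\Lat$. It acts on the $n$th factor as $2$ through the source and as $2^n$ through the target, and these actions agree. So the factors with $n \neq 1$ vanish.

For $n=1$ both functors are additive. Additive functors from $\Lat$ to $\Q$-modules are the same as modules over $\Z \otimes_\bbS \Q \simeq \Q$, so this factor is $\Omega^\infty A$. Thus endomorphisms are classified by $\Q[u]$, where $u$ is the derivative.
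\end{proof}

\subsection{Fibers in positive characteristic}

The next lemma is the spectral form of Serre--Tate coordinates; compare \cite[\S 6.2]{EllII}.

\begin{lem}\label{lem.ST}
Let $\kappa$ be algebraically closed of characteristic $p$, let $\bH$ be a connected $p$-divisible group over $\kappa$ with formal group $H$, and let $N = \Z^r$. For an Artinian $\kappa$-algebra $A$ with residue field $\kappa$, the space of extensions of $N[1/p]/N$ by $\bH_A$ is naturally equivalent to $H(A)^r$.
\end{lem}

\begin{proof}
Consider the cofiber sequence $N \to N[1/p] \to N[1/p]/N$. It shows that an extension $\bG$, together with a lift of $N[1/p] \to N[1/p]/N$ to $\bG(A)$, is the same as a map $N \to \bH(A) = H(A)$. So it suffices to show that the space of lifts is contractible.

We have $\bG(\kappa) = N[1/p]/N$. Let $K$ be the fiber of $\bG(A) \to \bG(\kappa)$, taken in $\Z$-module spectra. We must show that there are no nonzero maps from shifts of $N[1/p]$ to $K$. This will follow if a single power of $p$ kills $\pi_* K$.

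Factor $A \to \kappa$ into finitely many maps $A' \to A''$, each a pullback of some map $\kappa \to \kappa \oplus \Sigma^{m+1}\kappa$ with $m \geq 0$. The functor $\bG$ is a filtered colimit of affine schemes, so it preserves these pullbacks as a functor to connective $\Z$-modules. Hence every homotopy group of the fiber of $\bG(A') \to \bG(A'')$, including $\pi_{-1}$, embeds in a homotopy group of the tangent space
\[ \mathrm{fib}\big(\bG(\kappa \oplus \Sigma^{m+1}\kappa) \to \bG(\kappa)\big) . \]
On the tangent space the group law agrees with the $\kappa$-linear addition, so these groups are killed by $p$.
\end{proof}

\begin{prop}\label{prop.fiber}
Let $(R,G)$ be versal, and let $H$ be a formal group of finite height $h$ over $k = \overline{\F}_p$. Then $B = B(G,H)$ is discrete.
\end{prop}

\begin{proof}
Write $B_0 = \pi_0 B$, and let $\Spec D$ be the height $h$ stratum of $\Spec \pi_0 R$ at $p$. By Lazard's theorem, isomorphisms between formal groups of exact height $h$ in characteristic $p$ are classified by an ind-\'etale algebra. So $B_0$ is ind-\'etale over $D \otimes_{\F_p} k$, and hence over $D$. Since $D$ is regular, Popescu's theorem shows that $B_0$ is ind-smooth over $k$.

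By \cite[\S 7.4.3]{HA}, it suffices to prove that $\mathbb{L}_{B_0/B} = 0$. Since $D$ is noetherian, we may check this after base change to each residue field of $D$. The resulting algebras are ind-\'etale over a field, so their local rings are fields. It is therefore enough to show that $\mathbb{L}_{B_0/B}$ vanishes at each point $y : B_0 \to \kappa$ with $\kappa$ algebraically closed.

Such a point consists of a map $x : R \to \kappa$ and an isomorphism $H_\kappa \simeq G_x$. Let $\bH$ be the connected $p$-divisible group of $H_\kappa$, and choose an isomorphism of the \'etale quotient of $\bG_x$ with $(\Q_p/\Z_p)^r$. Let $A$ be an Artinian $\kappa$-algebra with residue field $\kappa$. By (c), a lift of $y$ to a map $B \otimes_k \kappa \to A$ is a deformation of $\bG_x$ together with an identification of its connected part with $\bH_A$. This is an extension of $(\Q_p/\Z_p)^r$ by $\bH_A$. (Its identification with $\bG_x$ over $\kappa$ is no further datum, by Lemma \ref{lem.ST} for $A=\kappa$.)

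By Lemma \ref{lem.ST}, the formal completion of $B \otimes_k \kappa$ at $y$ is therefore $H_\kappa^r = \Spf \kappa[[t_1,\ldots,t_r]]$. This equivalence is induced by a map
\[ B \otimes_k \kappa \longrightarrow \kappa[[t_1,\ldots,t_r]] , \]
which is an equivalence on cotangent complexes at $y$. Its target is discrete, so it factors through a map $g : B_0 \otimes_k \kappa \to \kappa[[t_1,\ldots,t_r]]$.

The rings $B$ and $B_0$ have the same points in $\kappa[\epsilon]/\epsilon^2$, so $g$ is an isomorphism on classical cotangent spaces. Let $C$ be either the source or the target of $g$. Then $C$ is ind-smooth or a power series ring, so $\pi_*(\kappa \otimes_C \kappa)$ is the exterior algebra on the classical cotangent space. Hence $g$ induces an equivalence on $\kappa \otimes_C \kappa$. The cotangent complex of $\kappa \otimes_C \kappa$ at its augmentation is $\Sigma\, \mathbb{L}_{C/\kappa} \otimes_C \kappa$, so $g$ is also an equivalence on cotangent complexes at $y$.

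By two-out-of-three, the same holds for $B \otimes_k \kappa \to B_0 \otimes_k \kappa$.
\end{proof}

\subsection{The flatness theorem}

\begin{thm}\label{thm.flat}
Every versal family is flat.
\end{thm}

\begin{proof}
By Observation \ref{obs.flat}, we may take $H$ to be the universal formal group law over $L$. Put $B = B(G,H)$. By Landweber exactness, $\pi_0 B$ is flat over $L$. So we must show that $K = \tau_{\geq 1}B$ vanishes. Flatness of $\pi_0 B$ also gives
\[ K \otimes_L L' \simeq \tau_{\geq 1} B(G,H_{L'}) \]
for every discrete $L$-algebra $L'$.

First take $L' = L \otimes \Q$. By (b), both formal groups are then defined over discrete $\Q$-algebras, so they are Zariski-locally additive. Lemma \ref{lem.rational} gives $K \otimes \Q = 0$.

Next fix a prime $p$, and take $L' = (L/I_h)[v_h^{-1}]$ with $h \geq 1$. By Lazard's theorem, over a faithfully flat extension of $L'$ the group $H$ is pulled back from $\overline{\F}_p$. So Proposition \ref{prop.fiber} gives $(K/I_h)[v_h^{-1}] = 0$.

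By (c), the heights of $G$ at $p$ are bounded. So $I_h$ generates the unit ideal of $\pi_0 B$ for large $h$, and then $K/I_h = 0$. If $K/I_{h+1} = 0$, then $v_h$ acts invertibly on $K/I_h$, and so $K/I_h = 0$. By descending induction, $K/p = 0$. This holds for every $p$, so $K \simeq K \otimes \Q = 0$.
\end{proof}

\section{Geometry}\label{s.geometry}

\subsection{Foundations of motivic spectra}

Fix a motivic category $\C$. For a presheaf of spaces $X$ on smooth $\Z$-schemes and $A \in \CAlg(\C)$, we write $A(X)$ for the ring spectrum of maps $\Sigma^\infty_+ X \to A$. If $X$ is pointed, we write $\widetilde{A}(X)$ for the reduced part. The object $T = \Sigma^\infty \bbP^1$ is invertible.

The Picard stack $\Pic = B\mathbb{G}_m$ is a sheaf of connective $\Z$-modules. So we have a contravariant functor $\Lambda \mapsto \Pic^\Lambda = \Hom(\Lambda,\Pic)$ on $\Lat$.

An \emph{orientation} of $A$ is a class in $\widetilde{A}^{2,1}(\Pic)$ that restricts to the canonical class on $\bbP^1$. A \emph{periodic orientation} is a class in $\widetilde{A}^{0,0}(\Pic)$ that restricts to a unit in $\widetilde{A}^{0,0}(\bbP^1) = A_{2,1}$. We use the following results of \cite{AI} and \cite[\S\S 5--9]{AHI1}.
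\begin{enumerate}
\item[(M1)] The map $\bbP^\infty \to \Pic$ is an equivalence after applying $\Sigma^\infty$, and oriented rings satisfy the projective bundle formula.
\item[(M2)] Algebraic cobordism $\MGL$ and its periodization $M = \MGL[u^{\pm 1}]$ are $\Einf$ rings. Homotopy ring maps out of them classify orientations and periodic orientations, respectively.
\item[(M3)] If $A \in \CAlg(\MS_\Z)$ is periodically oriented, then
\[ A \otimes M \simeq A[b_0^{\pm 1},b_1,b_2,\ldots] , \]
a direct sum of copies of $A$. The $b_i$ are the coefficients of the power series relating the two periodic orientations.
\end{enumerate}

\begin{obs}\label{obs.quillen}
Suppose that $A$ is orientable. By (M1), $A(\Pic^{\Z^r})$ is the limit of the rings $A((\bbP^n)^r)$, in which reduced classes are nilpotent. So it is complete with respect to any finite set of elements of its augmentation ideal.

If $A$ has a periodic orientation, then
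\[ \pi_* A(\Pic^{\Z^r}) = \pi_*\Gamma(A)[[t_1,\ldots,t_r]] . \]
Thus $\Lambda \mapsto A(\Pic^\Lambda)$ is a formal group over $\Gamma(A)$, which we call its \textbf{Quillen formal group}. Its formation is compatible with ring maps $A \to A'$.
\end{obs}

\subsection{Orientation classifiers}

\begin{defn}\label{def.or}
Let $(R,G)$ be a family and let $A \in \CAlg(\C)$. A \textbf{preorientation} of $G$ in $A$ is a natural transformation
\[ e : \oO_G(\Lambda) \longrightarrow A(\Pic^\Lambda) \]
of functors $\Lat \to \CAlg(\Sp)$. Its value at $\Lambda = 0$ makes $A$ an $R$-algebra. Given a coordinate $x$, the composite
\[ \omega \xrightarrow{x} I \xrightarrow{e} \widetilde{A}(\Pic) \to \widetilde{A}(\bbP^1) \]
determines a map of $A$-modules $\beta : \omega \otimes_R A \to T^{-1} \otimes A$. We call $e$ an \textbf{orientation} of $G$ if $\beta$ is an equivalence. We write $\Or_G(A)$ for the space of these.
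\end{defn}

\begin{obs}\label{obs.oriented}
If $\beta$ is an equivalence, then $e \circ x \circ \beta^{-1}$ is an orientation of $A$. Products of reduced classes on $\bbP^1$ then vanish, so $\beta$ does not depend on $x$. In particular, neither does $\Or_G$.

The powers of $\beta$ define a ring map $\omega^\star \to A_{2*,*}$. By naturality of $e$ for the diagonal $\Z \to \Z^2$, this map carries the formal group law of $x$ to that of the orientation. So there is a Conner--Floyd map for $A$.
\end{obs}

\begin{prop}\label{prop.classifier}
The functor $\Or_G$ is corepresented by a ring $E_G \in \CAlg(\C)$, which depends functorially on $(R,G)$. Moreover:
\begin{enumerate}
\item $E_G$ is the image of the corresponding ring in $\MS_\Z$;
\item for a map $R \to R'$ of connective rings, $E_{G_{R'}} \simeq E_G \otimes_R R'$.
\end{enumerate}
\end{prop}

\begin{proof}
The functor of preorientations is accessible and preserves limits, so it is corepresentable. Over the corepresenting ring, $\beta$ is a map between invertible modules, so its cofiber is dualizable. Killing this cofiber is a smashing localization, and it yields $E_G$. Functoriality follows from the Yoneda lemma.

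For (1), let $F : \MS_\Z \to \C$ have right adjoint $F_*$. Then $A$ and $F_*A$ have the same preorientations. The functor $F_*$ commutes with tensoring with $\omega$ and with $T^{-1}$, so it carries orientations to orientations. The converse holds because $A$ is an algebra over $FF_*A$. Hence $\Or_G(A) \simeq \Or_G(F_*A)$.

For (2), we must see that an orientation of $G_{R'}$ is the same as an orientation of $G$ together with an extension of $R \to \Gamma(A)$ over $R'$. Neither exists unless $A$ is orientable. In that case the claim follows from the completeness in Observation \ref{obs.quillen}.
\end{proof}

\begin{prop}\label{prop.periodic}
Suppose that $A_0 \in \CAlg(\C)$ admits a periodic orientation. Let $P = \tau_{\geq 0}\Gamma(A_0)$, and let $H$ be the Quillen formal group. For $A_0$-algebras $A$ there is a natural equivalence
\[ \Or_G(A) \simeq \Map_{\CAlg_P}(B(G,H),\Gamma(A)) . \]
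Consequently, $E_G \otimes A_0 \simeq B(G,H) \otimes_P A_0$.
\end{prop}

\begin{proof}
By Observation \ref{obs.quillen}, we have $A(\Pic^\Lambda) \simeq \Hom_P(C_H(\Lambda),\Gamma(A))$. As in the proof of Lemma \ref{lem.isom}, a preorientation is therefore a ring map $R \to \Gamma(A)$ together with a homomorphism $H \to G$ over $\Gamma(A)$.

The map induced on dualizing lines by this homomorphism is $\Gamma(\beta)$. The source and target of $\beta$ are retracts of finite free $A$-modules, so $\beta$ is an equivalence if and only if $\Gamma(\beta)$ is. Thus orientations correspond to isomorphisms.
\end{proof}

\begin{rem}\label{rem.betti}
For $\C = \Sp$, the object $\Pic^\Lambda$ becomes $K(\Lambda^\vee,2)$. So an orientation of $G$ in $A$ exists only if $A$ is complex periodic, and it is then an identification of $G$ with the Quillen formal group of $A$. By \cite[\S 4.3]{EllII}, $E_G$ is Lurie's orientation classifier.
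\end{rem}

\section{Homotopical geometry}\label{s.hgeometry}

\begin{thm}\label{thm.CF}
Let $(R,G)$ be a family such that $\pi_0 G$ is Landweber exact. Then $E_G$ realizes $\pi_0 G$ in every motivic category if and only if $(R,G)$ is flat.
\end{thm}

\begin{proof}
Both conditions are Zariski-local on $R$, by Observation \ref{obs.flat} and Proposition \ref{prop.classifier}(2). So we may assume that $\omega$ is trivial. Write $E = E_G$. The class $e(x)$ is a periodic orientation, which gives a homotopy ring map $M \to E$. Fix a compact $Y$. The Conner--Floyd map becomes
\[ \varphi_X : \pi_0 R \otimes_L M_{**}(Y;X) \longrightarrow E_{**}(Y;X) . \]
Write $LB = L[b_0^{\pm 1},b_1,\ldots]$ for the ring classifying an isomorphism between two formal group laws, and put $W = \pi_0 R \otimes_L LB$. We evaluate $\varphi$ on $M \otimes X$, expanding $M \otimes M$ by (M3) in two ways.

First expand it as a module over its left factor, and expand $E \otimes M$ as a module over $E$. The map $M \to E$ respects the classes $b_i$. So $\varphi_{M \otimes X}$ is a direct sum of copies of $\varphi_X$, indexed by the monomials in the $b_i$.

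Now expand $M \otimes M$ as a module over its right factor. This gives
\[ M_{**}(Y;M \otimes X) \cong LB \otimes_L M_{**}(Y;X) , \]
and so identifies $\varphi_{M \otimes X}$ with the multiplication map
\begin{equation}\label{eq.mult}
W \otimes_L M_{**}(Y;X) \longrightarrow (E \otimes M)_{**}(Y;X) .
\end{equation}
Here $W \to \pi_0\Gamma(E \otimes M)$ classifies the isomorphism between the formal group laws of the two factors.

Let $P = \tau_{\geq 0}\Gamma(M)$, let $H$ be its Quillen formal group, and let $B = B(G,H)$. Then $\pi_0 B = W \otimes_L \pi_0 P$. Proposition \ref{prop.periodic} gives $E \otimes M \simeq B \otimes_P M$, and the resulting map out of $W$ classifies the same isomorphism. Since $Y$ is compact, we have an equivalence of mapping spectra
\[ \mathrm{map}(Y, E \otimes M \otimes X) \simeq B \otimes_P \mathrm{map}(Y, M \otimes X) . \]
If $(R,G)$ is flat, then $B$ is flat over $P$. The homotopy groups of the right side are then $W \otimes_L \pi_*\mathrm{map}(Y,M \otimes X)$. So \eqref{eq.mult} is an isomorphism, and hence so is its summand $\varphi_X$.

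For the converse, take $\C = \SH(\Q)$ and $X = Y = \mathbf{1}$. By the Hopkins--Morel theorem \cite{Hoy}, $\Gamma(M)$ is connective with $\pi_0 \Gamma(M) = L$. So $\Gamma(E \otimes M) = B$, and \eqref{eq.mult} says that $\pi_* B \cong W \otimes_L \pi_* P$. Since $W$ is flat over $L$, the module $B$ is flat over $P$. Hence $B \otimes_P L$ is flat over $L$, and Observation \ref{obs.flat} applies.
\end{proof}

\section{Realization}\label{s.realization}

\subsection{Families of $p$-divisible groups}

\begin{proof}[Proof of Theorem \ref{thm.lurie}]
The family $(R^{\mathrm{un}},G)$ depends functorially on $(R_0,\bG_0)$, and we take its orientation classifier $E_G$. The family is versal by Example \ref{ex.versal}, so it is flat by Theorem \ref{thm.flat}. Now apply Theorem \ref{thm.CF}, Proposition \ref{prop.classifier}(1) and Remark \ref{rem.betti}.
\end{proof}

The universal property also determines automorphisms. Mazel-Gee asked how the $\Einf$ automorphisms of a motivic Morava $E$-theory compare with the Morava stabilizer group \cite{MG2}. For the completed theory over a field, they agree.

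\begin{cor}
Let $G_0$ be a formal group of height $n$ over a finite field $k$ of characteristic $p$, and let $F$ be a field of characteristic different from $p$. Let $E \in \CAlg(\SH(F))$ be the ring associated to the universal deformation of $G_0$, and let $\widehat{E}$ be its $I_n$-completion. Then the space of ring endomorphisms of $\widehat{E}$ is discrete, and is the group $\mathrm{Aut}(k,G_0)$.
\end{cor}

\begin{proof}
By \cite{Hoy} and the Conner--Floyd isomorphism, $\Gamma(E)$ is connective, and $\pi_0 \Gamma(E)$ is the Lubin--Tate ring. So the same is true of $P = \Gamma(\widehat{E})$. Let $H$ be its Quillen formal group, and let $B = B(G,H)$. The ideal $I_n$ is intrinsic to a formal group, so every ring map $E \to \widehat{E}$ extends uniquely over $\widehat{E}$. By Proposition \ref{prop.periodic}, the space in question is $\Map_{\CAlg_P}(B,P)$.

By flatness, $B \otimes_P k$ is discrete. It classifies a map from $k$ together with an isomorphism between the two resulting copies of $G_0$, so it is ind-\'etale over $k$. Thus $\mathbb{L}_{B/P} \otimes_P k = 0$. The complete ring $P$ is obtained from $k$ by limits and square-zero extensions by $I_n$-power torsion modules. So every map $B \to k$ lifts uniquely to $P$, and these maps form the set $\mathrm{Aut}(k,G_0)$.
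\end{proof}

\subsection{The Tate curve}

Write $\bbS[[q]]$ for the $q$-completion of $\bbS[\mathbb{N}]$, and put $\bbS((q)) = \bbS[[q]][q^{-1}]$. The stable stems are finitely generated, so both rings are flat over $\bbS$.

\begin{lem}\label{lem.tate}
The Tate curve over $\Z((q))$, together with the isomorphism of its formal group with $\Gm$, lifts to a strict elliptic curve over $\bbS((q))$.
\end{lem}

\begin{proof}
Let $Z$ be the stack of strict elliptic curves equipped with an isomorphism of their formal group with $\Gm$. It is affine over $\Ms$ by Lemma \ref{lem.isom}. Its truncation is an affine scheme, because the map from $\Mell$ to the stack of formal groups is affine: a formal coordinate determines a unique adapted Weierstrass equation. Hence $Z$ is affine, and its functor of points preserves limits.

Put $A = \bbS((q))$ and $A_0 = \Z((q))$. We must lift a given point of $Z(A_0)$ to $Z(A)$. Each higher homotopy group of $A$ has finite exponent, so
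\[ A \simeq A_0 \times_{\prod_p (A_0)^\wedge_p} \prod_p A^\wedge_p . \]
It therefore suffices to lift from $(A_0)^\wedge_p$ to $A^\wedge_p$, for each $p$. Choose a tower of connective rings $\bbS_m$ in which $p$ is nilpotent, such that $N^\wedge_p \simeq \lim_m N \otimes \bbS_m$ for all connective spectra $N$ \cite[\S 8.1.2]{SAG}. We need compatible lifts along the maps $A \otimes \bbS_m \to A_0 \otimes \bbS_m$.

These maps are isomorphisms on $\pi_0$. Strict elliptic curves and $p$-divisible groups both commute with the limit of a Postnikov tower, so the Serre--Tate theorem applies to them. It thus suffices to lift the $p$-divisible group of the Tate curve, compatibly with its subgroup $\mu_{p^\infty}$.

Over $\bbS[q^{\pm 1}]$, the element $q$ defines a map from $\Z$ to the strict multiplicative group. Let $\bG$ be the $p$-power torsion of the cofiber. Its $p^j$-torsion is the disjoint union, over $0 \leq a < p^j$, of the spectra of the spherical group rings of the groups $\langle q,y \mid y^{p^j} = q^a \rangle$. These are finite free over $\bbS[q^{\pm 1}]$. So $\bG$ is a $p$-divisible group, and is an extension of $\Q_p/\Z_p$ by $\mu_{p^\infty}$. Over $\Z((q))$ it is the $p$-divisible group of the Tate curve \cite[VII]{DR}. Its identity component is $\Gm$ wherever $p$ is nilpotent, as required.
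\end{proof}

The group $\{\pm 1\} = \mathrm{Aut}(\Z)$ acts naturally on all strict abelian group objects. So Lemma \ref{lem.tate} gives a map
\begin{equation}\label{eq.tate}
\Spec \bbS((q)) \times B\{\pm 1\} \longrightarrow \Ms ,
\end{equation}
along which the universal formal group pulls back to the sign twist of $\Gm$.

\subsection{The sheaf of motivic elliptic spectra}

The formal completion of $\Mbar$ along its cusp is $\Spf \Z[[q]] \times B\{\pm 1\}$, with universal curve the sign twist of the Tate curve \cite[VII]{DR}.

\begin{constr}\label{constr.sheaf}
Let $U$ be affine and \'etale over $\Mbar$. Let $U_0 \subset U$ be the cusp divisor, and let $U^\circ$ be its affine complement. We associate three families to $U$.
\begin{itemize}
\item The chart $U^\circ$ of $\Mell$ lifts uniquely to an \'etale chart $\Spec R^\circ$ of $\Ms$. Let $G^\circ$ be its formal group.
\item The scheme $U_0$ is \'etale over $B\{\pm 1\}$, and hence over $\Z$. Let $\bbS_{U_0}$ be its \'etale lift to $\bbS$, and put $\widehat{R} = \bbS_{U_0}[[q]]$. Let $\widehat{G}$ be the twist of $\Gm$ by the double cover of $U_0$. The ring $\pi_0\widehat{R}$ is the completion of $\oO(U)$ along $U_0$.
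\item Put $\widehat{R}^\circ = \widehat{R}[q^{-1}]$, and let $\widehat{G}^\circ$ be the base change of $\widehat{G}$.
\end{itemize}
From \eqref{eq.tate} we obtain a map $\Spec \widehat{R}^\circ \to \Ms$. On truncations it factors through $U^\circ$, and this factorization lifts uniquely to $\Spec R^\circ$ by \'etaleness. So we have maps of families
\[ (R^\circ,G^\circ) \longrightarrow (\widehat{R}^\circ,\widehat{G}^\circ) \longleftarrow (\widehat{R},\widehat{G}) , \]
functorially in $U$. We define
\[ \oO^\mot(U) = E_{G^\circ} \times_{E_{\widehat{G}^\circ}} E_{\widehat{G}} \in \CAlg(\MS_\Z) . \]
\end{constr}

\begin{proof}[Proof of Theorem \ref{thm.ell}]
The family $(R^\circ,G^\circ)$ is flat by Example \ref{ex.versal} and Theorem \ref{thm.flat}. The other two families are \'etale-locally flat base changes of $(\bbS,\Gm)$, so they are flat by the same results and Observation \ref{obs.flat}. By Theorem \ref{thm.CF}, all three orientation classifiers realize their formal groups in every motivic category. The pullback defining $\oO^\mot(U)$ is preserved by the exact functor $\MS_\Z \to \C$.

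Choose a coordinate on the formal group over $U$, and use its restrictions as coordinates for the three families. With the evident notation, there is an exact sequence
\[ 0 \to \omega^\star(U) \to \omega^\star(U^\circ) \oplus \omega^\star(\widehat{U}) \to \omega^\star(\widehat{U}^\circ) \to 0 \]
of $\omega^\star(U)$-modules. Its last term is flat, so it stays exact after tensoring with the module $\MGL_{**}(Y;X) \otimes_L \omega^\star(U)$. For compact $Y$, the Mayer--Vietoris sequence of the pullback is therefore short exact, and gives
\begin{equation}\label{eq.CFU}
\oO^\mot_\C(U)_{**}(Y;X) \cong \MGL_{**}(Y;X) \otimes_L \omega^\star(U) .
\end{equation}

In $\MS_\Z$, take $X = Y = \mathbf{1}$. We see that the coefficient ring of $\oO^\mot(U)$ injects into the product of those of $E_{G^\circ}$ and $E_{\widehat{G}}$, and that it receives a ring map from $\omega^\star(U)$. The orientations of these two rings agree in $E_{\widehat{G}^\circ}$, so they lift to a class for $\oO^\mot(U)$. By the injectivity, this class is an orientation with the correct formal group law, and \eqref{eq.CFU} is its Conner--Floyd map. So $\oO^\mot_\C(U)$ realizes the formal group over $U$.

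The functor $\oO^\mot_\C$ takes finite disjoint unions to products. Let $U' \to U$ be an affine \'etale cover, with \v{C}ech nerve $U'_\bullet$. By \eqref{eq.CFU}, for compact $Y$ the cosimplicial group $[\Sigma^{**}Y,\oO^\mot_\C(U'_\bullet)]$ is the Amitsur complex of the $\oO(U)$-module $[\Sigma^{**}Y,\oO^\mot_\C(U)]$. This complex is a resolution, by faithfully flat descent. Since $\C$ is compactly generated, it follows that
\[ \oO^\mot_\C(U) \simeq \lim \oO^\mot_\C(U'_\bullet) . \]
So $\oO^\mot_\C$ is a sheaf on affine \'etale charts, and it extends uniquely to the \'etale site. This proves (1).

If $U$ lies over $\Mell$, then $U_0$ is empty and $\oO^\mot(U) = E_{G^\circ}$. A ring map $R^\circ \to \Gamma(A)$ is a strict elliptic curve over $\Gamma(A)$ together with a lift to $U$ of the underlying classical curve. So (2) is Proposition \ref{prop.classifier}. Finally, (3) follows from Remark \ref{rem.betti}, since $\oO^{\mathrm{top}}$ is the sheaf of topological orientation classifiers of these same families \cite[\S 7]{EllII}.
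\end{proof}

\end{document}
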